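\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}

\title[Denominators at a single prime]{Denominators at a single prime for Picard--Fuchs equations of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

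\begin{document}

\begin{abstract}
We prove a converse to Eisenstein's theorem, at a single prime, for Picard--Fuchs equations of abelian type. Take an irreducible such equation with rational monodromy, and a Hodge generic algebraic point. At every large prime~$p$, every non-zero solution with algebraic initial conditions has $p$-adic logarithmic growth at least half the width of the Hodge filtration. This exponent is optimal. At an arbitrary point, boundedness at one large prime forces a strong Hodge-theoretic condition on the initial value.

The proof rests on a transcendence theorem: the eigenspaces of crystalline Frobenius on the de Rham cohomology of an abelian variety are semistable with respect to the subspaces defined over~$\Qb$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Eisenstein, only finitely many primes divide the denominators of an algebraic power series. We start from the following conjectural converse (see~\cite{An04,LL}).

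\begin{conj}[Andr\'e--Christol]\label{AC}
Let $N$ be a vector bundle with connection on a smooth curve $S$ over~$\Qb$. Let $Y$ be a formal horizontal section at a point $x\in S(\Qb)$, with coefficients in~$\Qb$. If these coefficients are integral at all places above all but finitely many primes, then $Y$ is algebraic.
\end{conj}

It is essential that $x$ is a non-singular point, as the expansion of the complete elliptic integral at a cusp shows. For connections of rank one, and for primitives of algebraic differentials, the conjecture follows from the algebraicity theorems of the Chudnovskys, Andr\'e and Bost (see~\cite{An04,Bo}). Lam and Litt~\cite{LL} have extended the conjecture to non-linear equations and to a weaker integrality hypothesis. They prove it for Picard--Fuchs equations when the initial condition is a cycle class, among other cases. Ren~\cite{Re} treats K3 Picard--Fuchs equations with initial conditions in the Hodge line. These results use infinitely many primes at once.

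Here we ask what can be said at one prime. By a \emph{place} we mean an embedding $\p:\Qb\to\Qb_p$, with $|p|=1/p$. The \emph{logarithmic growth} of a vector of power series $Y=\sum a_nt^n$ is
\[
\lambda_\p(Y)=\max\Bigl\{0,\ \limsup_{n\to\infty}\frac{\log|a_n|}{\log n}\Bigr\}.
\]
If $\lambda_\p(Y)>0$, then the powers of~$p$ in the denominators of the $a_n$ are unbounded.

Dwork showed that the growth of the solutions of a Picard--Fuchs equation is governed by the slopes of Frobenius (see~\cite{Ka,CT}). At an ordinary prime there are bounded solutions with coefficients in~$\Qb_p$. Whether a solution of small growth can have \emph{algebraic} initial conditions is a question of transcendence. We address it for the connections of \emph{abelian type}, that is, those obtained by tensor operations from the de Rham cohomology of an abelian scheme $\cA\to S$. Throughout we assume that the algebraic monodromy group of $\cA$ is connected, which holds after a finite \'etale cover.

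\begin{theorem}\label{main}
Let $N$ be an irreducible connection of abelian type whose monodromy has rational traces, and let $w$ be the width of its Hodge filtration. Let $x\in S(\Qb)$ be Hodge generic, or such that $\cA_x$ has no simple factor of type~IV.

Then, for all but finitely many primes~$p$, for every place $\p$ above~$p$, and for every non-zero formal horizontal section $Y$ of $N$ at~$x$ with coefficients in~$\Qb$, we have
\[
\lambda_\p(Y)\geq w/2.
\]
\end{theorem}

The excluded primes do not depend on~$Y$. For instance, take the Legendre equation at an algebraic point without complex multiplication. For all large~$p$, every non-zero solution $\sum a_nt^n\in\Qb[[t]]$ has $|a_n|\geq n^{1/2-o(1)}$ along a sequence of indices~$n$. The exponent $1/2$ is attained at every large supersingular prime.

Theorem~\ref{main} is the first case of a statement which covers all points and all irreducible connections of abelian type. The depth $\delta_\p(N)$, the semisimple points and the extremal vectors are defined in~\S\ref{sec:def}.

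\begin{theorem}\label{general}
Let $N$ be an irreducible connection of abelian type and let $x\in S(\Qb)$. Outside the places above a finite set of primes, the following hold for every non-zero formal horizontal section $Y$ at $x$ with coefficients in~$\Qb$.
\begin{enumerate}
\item If $x$ is semisimple, then $\lambda_\p(Y)\geq\delta_\p(N)$ for every~$\p$.
\item If $\lambda_\p(Y)=0$ for a single~$\p$, then the initial value of $Y$ is extremal.
\item If $N$ is not trivial, there are a Galois number field $K$ and an element $\sigma\in\Gal(K/\Q)$ such that $\lambda_\p(Y)>0$ whenever $\p$ has Frobenius element~$\sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corK3}
Let $X\to S$ be a family of polarised K3 surfaces over~$\Qb$. Let $N$ be the generically transcendental part of $H^2_{dR}(X/S)$, and assume that its connected monodromy group is irreducible. Let $x\in S(\Qb)$ be such that $X_x$ is not of CM type.

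Then, at every place above every large prime, every non-zero formal horizontal section $Y$ of $N$ at $x$ over $\Qb$ has $\lambda_\p(Y)>0$. If the field of Hodge endomorphisms of the transcendental lattice of $X_x$ is totally real, then $\lambda_\p(Y)\geq1$.
\end{corollary}

\begin{corollary}\label{corAC}
Conjecture~\ref{AC} holds for connections of abelian type.
\end{corollary}

We do not treat general Picard--Fuchs equations, nor the weaker integrality hypothesis of~\cite{LL}. At ordinary primes one expects growth $w$ at Hodge generic points, and in general we only obtain half of it.

The transcendence input is Theorem~\ref{semistable}. In an irreducible constituent $V$ of the de Rham cohomology of an abelian variety, a sum $V'$ of Frobenius eigenspaces meets every subspace $W$ defined over $\Qb$ in dimension at most $\dim V'\cdot\dim W/\dim V$. This is a crystalline counterpart of a case of Waldschmidt's algebraic subgroup theorem~\cite{Wa}, with Frobenius in place of the period lattice. Its proof uses Laurent's interpolation determinants~\cite{La} and Philippon's zero estimate~\cite{Ph}. We work on the universal vector extension, whose use in transcendence goes back to Chudnovsky~\cite{Ch}. The idea of playing the Galois-stable set of torsion points against an abelian subvariety of a special fibre appears in the work of Xie and Yang~\cite{XY}.

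\subsection*{Outline of the paper}
Section~\ref{sec:def} contains the definitions. In section~\ref{sec:proof} we deduce the results above from one inequality, Proposition~\ref{key}.

That inequality has two ingredients. Section~\ref{sec:growth} bounds the growth of a solution from below by the Frobenius slope of its initial value. Section~\ref{sec:semistable} bounds from below the slope of a vector defined over~$\Qb$. It relies on the determinant estimate of section~\ref{sec:det}, which does not depend on the rest of the paper.

\section{Connections of abelian type}\label{sec:def}

\subsection{Setting}
We view $\Qb$ as a subfield of~$\C$. Let $S$ be a smooth connected curve over~$\Qb$, let $\cA\to S$ be an abelian scheme, and let $H=H^1_{dR}(\cA/S)$ with its Gauss--Manin connection. We fix $x\in S(\Qb)$ and a local parameter $t$ at~$x$, and we put $A=\cA_x$ and $H_B=H^1(A(\C),\Q)$.

Let $G\leq GL(H_B)$ be the Zariski closure of the monodromy, and let $\g$ be its Lie algebra. The $\Q$-group $G$ is connected by assumption, and it is semisimple by~\cite[4.2.9]{De71}.

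A connection is \emph{of abelian type} if it is a subquotient of a direct sum of connections $H^{\otimes a}\otimes H^{\vee\otimes b}$. These connections have regular singularities, and horizontal morphisms commute with the extension from $\Qb$ to~$\C$. They therefore correspond to the representations of $G_{\Qb}$, and they form a semisimple category. Since $G$ is defined over~$\Q$, the group $\Gal(\Qb/\Q)$ acts on the irreducible ones through a finite quotient. We write this action $N\mapsto N^\sigma$.

A \emph{solution} of $N$ is a horizontal section of $N\otimes\Qb[[t]]$. We regard it as a vector of power series by means of a fixed frame of $N$ near~$x$.

\subsection{Depth and extremal vectors}
The Lie algebra $\g$ is the fibre of a subvariation of Hodge structure of $\End(H)$, by~\cite[Th.~1]{An92}. Hence the Mumford--Tate group $M$ of $A$ acts on~$\g$, and it acts by inner automorphisms because it is connected. We denote by $\m\leq\g$ the image of $\Lie M$ in $\operatorname{Der}(\g)=\g$. We denote by $\mu\in\m_\C$ the element which acts on $\g^{i,-i}$ by~$i$. Complex conjugation sends $\mu$ to~$-\mu$.

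Both $\m$ and $\mu$ act on $N_x\otimes\C$, for every $N$ of abelian type.

\begin{definition}
Let $N$ be irreducible. Its \emph{width} is the difference between the largest and the smallest eigenvalue of~$\mu$ on $N_x\otimes\C$. Its \emph{depth} $\delta(N)\geq0$ is the opposite of the smallest eigenvalue.

Let $K/\Q$ be a Galois number field through whose Galois group the action $N\mapsto N^\sigma$ factors. For a place $\p$ unramified in~$K$, with Frobenius element $\sigma$ of order~$f$, we put
\[
\delta_\p(N)=\frac1f\sum_{j=0}^{f-1}\delta(N^{\sigma^j}).
\]
\end{definition}

\begin{definition}
The point $x$ is \emph{semisimple} if $\m$ is semisimple. A vector $v\in N_x$ is \emph{extremal} if the $\m_\C$-module that it generates lies in the eigenspace of $\mu$ for the eigenvalue~$-\delta(N)$.
\end{definition}

\subsubsection{Remarks}\label{remarks}
\begin{enumerate}
\item If $x$ is Hodge generic, then $G\leq M$ by~\cite[Th.~1]{An92}, and so $\m=\g$. If $A$ has no factor of type~IV, then its Hodge group is semisimple. In both cases $x$ is semisimple.
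\item If the monodromy of $N$ has rational traces, then $N^\sigma\simeq N$ for all~$\sigma$. Taking complex conjugation, we see that the spectrum of $\mu$ is symmetric. Hence $\delta_\p(N)$ is half the width. Theorem~\ref{main} is therefore a special case of Theorem~\ref{general}(1).
\item Write $|Y|_r=\sup_n|a_n|r^n$ for $0<r<1$. Then $\lambda_\p(Y)$ is the infimum of the $\lambda>0$ such that $|Y|_r=O((-\log r)^{-\lambda})$ as $r\to1$.
\item A change of frame, a change of local parameter or a finite \'etale cover of $S$ affects $\lambda_\p(Y)$ only above finitely many primes, independent of~$Y$. This follows from Eisenstein's theorem.
\item The extremal case does occur. At a CM point of the Legendre family, the line $H^{0,1}$ is defined over~$\Qb$. It is the unit root line at every ordinary prime, and the corresponding solution is bounded there~\cite{Ka}.
\item At a supersingular prime, all solutions of the Legendre equation have growth at most~$1/2$, by a result of Dwork (see~\cite{CT}). A point defined over $\Q$ has infinitely many such primes~\cite{El}. So the constant in Theorem~\ref{main} cannot be increased.
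\end{enumerate}

\section{Proof of the main result}\label{sec:proof}

\subsection{Reduction to tensor powers of the adjoint connection}\label{cartan}
Let $N$ be irreducible, and let $k$ be the order of the centre of~$G$. Let $N^{(j)}$ be the quotient of $N^{\otimes j}$ whose highest weight is $j$ times that of~$N$. The ring $\bigoplus_jN^{(j)}_x$ is a ring of sections of line bundles on the flag variety of~$G$, so it is an integral domain.

The representation $N^{(k)}$ factors through the adjoint group. It is therefore a direct factor of the connection
\[
\T=\g^{\otimes\nu}
\]
for some~$\nu$, where $\g$ now also denotes the subconnection of $\End(H)$ with fibre~$\g$. A non-zero solution $Y$ of~$N$ gives a non-zero solution $Y^k$ of $N^{(k)}\subseteq\T$. By Remark~\ref{remarks}(3), at the places above all but finitely many primes, we have
\begin{equation}\label{power}
\lambda_\p(Y^k)\leq k\,\lambda_\p(Y).
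\end{equation}

\subsection{The key inequality}\label{idem}
Let $\T_B$ be the Betti fibre of $\T$ at~$x$. Let $\cZ_0$ and $\cZ_1$ be the centres of $\End_G(\T_B)$ and $\End_M(\T_B)$. The group $M$ acts on $\T_B$ through the adjoint group of~$G$, so $\cZ_0\subseteq\End_M(\T_B)$. Thus $\cZ_0$ and $\cZ_1$ generate a commutative semisimple $\Q$-algebra $\cZ$, whose elements are Hodge classes. We choose a Galois number field $K$ which splits~$\cZ$. It will be enlarged in~\S\ref{standing}.

The group $\Gal(K/\Q)$ permutes the primitive idempotents $\eps$ of $\cZ\otimes K$. For each $\eps$ there is a unique primitive idempotent $\tau$ of $\cZ_0\otimes K$ with $\tau\eps=\eps$. Then $\tau\T$ is an isotypic component of the connection~$\T$, and $\eps\T_x$ is an isotypic $M$-submodule of $\tau\T_x$. We define
\begin{align*}
a(\eps)=a(\tau)&=\text{the smallest eigenvalue of $\mu$ on $\tau\T_x$},\\
h(\eps)&=\text{the mean of the eigenvalues of $\mu$ on $\eps\T_x$}.
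\end{align*}
We have $h(\eps)\geq a(\eps)$, with equality if and only if $\mu$ acts on $\eps\T_x$ as the scalar~$a(\eps)$.

\begin{proposition}\label{key}
The following holds at the places $\p$ above all but finitely many primes. Let $\sigma\in\Gal(K/\Q)$ be the Frobenius element of~$\p$, and let $f$ be its order. Let $Y$ be a solution of $\T$ with $\eps Y(0)\neq0$. Then
\[
\lambda_\p(Y)\geq\frac1f\sum_{j=0}^{f-1}\bigl(h(\eps^{\sigma^j})-a(\eps^{\sigma^j})\bigr).
\]
\end{proposition}

\begin{proof}
Put $u=Y(0)$. We use the top slope $s(u)$ of a vector, defined in~\S\ref{standing}. Proposition~\ref{growth} gives
\[
\lambda_\p(Y)\geq\lambda_\p(\tau Y)\geq s(\tau u)-\frac1f\sum_ja(\eps^{\sigma^j}).
\]
As $\eps$ commutes with the linear Frobenius, we have $s(\tau u)\geq s(\eps u)$. The vector $\eps u$ is defined over~$\Qb$. By Corollary~\ref{tensor}, $s(\eps u)$ is at least the mean slope of $\eps\T_x$. By Lemma~\ref{mean}, this mean slope is $\frac1f\sum_jh(\eps^{\sigma^j})$.
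\end{proof}

\subsection{Proof of Theorem~\ref{general}}
Put $v=Y(0)$. We apply Proposition~\ref{key} to $Y^k$ and to the idempotents $\eps$ with $\eps v^k\neq0$. For these $\eps$, and for every $\sigma$, we have $a(\eps^\sigma)=-k\,\delta(N^\sigma)$.

\subsubsection*{Part (1)}
If $\m$ is semisimple, then $\mu$ has trace zero on every $\m_\C$-module. Hence $h(\eps^\sigma)=0$ for all~$\sigma$. We obtain $\lambda_\p(Y^k)\geq k\,\delta_\p(N)$, and we conclude by~\eqref{power}.

\subsubsection*{Part (2)}
If $\lambda_\p(Y)=0$, then $h(\eps)=a(\eps)$ whenever $\eps v^k\neq0$. Thus $v^k$ lies in an $\m$-module on which $\mu$ is the scalar $-k\delta(N)$.

Let $\gamma$ belong to the connected subgroup of $G_\C$ with Lie algebra $\m_\C$. Let $v'$ be the non-zero component of $\gamma v$ of largest $\mu$-weight. The ring of~\S\ref{cartan} is an integral domain, so $v'^k$ is a non-zero component of $(\gamma v)^k=\gamma v^k$. Therefore $v'$ has weight $-\delta(N)$, and $\gamma v=v'$. This shows that $v$ is extremal.

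\subsubsection*{Part (3)}
Fix $\eps$ with $\eps v^k\neq0$. All the terms of the sum in Proposition~\ref{key} are non-negative. It is thus enough to find $\sigma$ with $h(\eps^\sigma)>a(\eps^\sigma)$.

Suppose there is none. Then $\mu$ is the scalar $a(\tau^\sigma)$ on $\eps^\sigma\T_x$, for every~$\sigma$. On the complex conjugate of $\eps^\sigma\T_x$ it is therefore the scalar $-a(\tau^\sigma)$. By our supposition, this is the smallest eigenvalue of $\mu$ on the complex conjugate of $\tau^\sigma\T_x$. Hence $a(\tau^\sigma)$ is also the largest eigenvalue on $\tau^\sigma\T_x$. As $\mu\in\g_\C$ has trace zero on this space, it acts on it by zero.

The sum of the $\tau^\sigma\T$ is then a polarisable rational variation of type $(0,0)$ with an invariant lattice. Its monodromy is finite, hence trivial because $G$ is connected. So $N^{(k)}$ is trivial, and so is~$N$. This is a contradiction.\qed

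\subsection{Proof of the corollaries}
For Corollary~\ref{corAC}, we pass to a cover with connected monodromy and decompose the connection into irreducible factors. By Theorem~\ref{general}(3) and Chebotarev's theorem, an integral solution has zero component in every non-trivial factor. It is thus algebraic.

For Corollary~\ref{corK3}, we use the relative Kuga--Satake construction over $\Qb$ (see~\cite[\S5]{MP}). After a finite \'etale cover, it provides an abelian scheme $\cA\to S$ and an embedding of variations of Hodge structure $N(1)\to\End(H)$. So $N$ is of abelian type, and $\g$ acts faithfully on it. The actions on $N(1)_x$ of an element of $\Lie M$ and of its image in $\m$ differ by an operator commuting with~$\g$. This operator is a scalar of trace zero, so it vanishes. Hence $\m$ is the Lie algebra of the Hodge group of~$X_x$, and $N$ has width~$2$.

A non-zero extremal vector spans $H^{0,2}(X_x)$, and this line is then stable under the Hodge group. The transcendental lattice is irreducible, so its Hodge group is then commutative and $X_x$ is of CM type. This gives the first assertion. If the endomorphism field is totally real, then the Hodge group is semisimple by~\cite{Za}, and Theorem~\ref{general}(1) gives the second.\qed

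\section{Logarithmic growth and Frobenius slopes}\label{sec:growth}

The relation between growth and slopes was discovered by Dwork, and developed in~\cite{CT,Oh}. For large~$p$ we give a direct proof of the inequality that we need. Like the arguments of~\cite{Ka72,LL}, it exploits the fact that the Hodge filtration is not horizontal.

\subsection{Standing hypotheses}\label{standing}
We regard $\T$ as a direct factor of $\widetilde\T=\End(H)^{\otimes\nu}$, and the idempotents of~\S\ref{idem} as endomorphisms of $\widetilde\T_x$. The idempotents $\tau$ extend to horizontal endomorphisms of~$\widetilde\T$. All of them respect the Hodge filtration~$F$.

Hodge classes on $A$ are absolutely Hodge~\cite{De82}. We may thus enlarge $K$, keeping it Galois over~$\Q$, so that the following are defined over~$K$:
\begin{itemize}
\item $S$, $x$, $t$, $\cA$ and the chosen frames;
\item the endomorphisms of~$A$, and the elements of $\cZ$;
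\item finitely many Hodge classes of weight zero whose stabiliser is~$M$.
\end{itemize}

Let $\p$ be a place above~$p$. Let $O$ be the ring of integers of $K_\p$, and let $q=p^f$ be the cardinality of its residue field~$\kappa$. After discarding finitely many primes, we assume that $p$ is odd and unramified in~$K$, and that all the above data extend over $R=O[[t]]$. We extend the Frobenius $\sigma$ of $O$ to $R$ by $t\mapsto t^p$. We use two known facts.

\smallskip
(F1) Crystalline Frobenius is a horizontal $\sigma$-linear endomorphism $\varphi$ of $H\otimes R$. In a basis adapted to~$F^1$, it is the composite of the diagonal matrix $(1,\dots,1,p,\dots,p)$, of~$\sigma$, and of an invertible matrix over~$R$. This follows from~\cite[4.3.10]{BBM}. Hence there are a grading $\widetilde\T\otimes R=\bigoplus\widetilde\T^i$ which splits~$F$, and an $R$-linear automorphism~$\gamma$, such that
\begin{equation}\label{FL}
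\varphi\Bigl(\sum_iy_i\Bigr)=\gamma\Bigl(\sum_ip^i\sigma(y_i)\Bigr)\qquad\text{for }y_i\in\widetilde\T^i.
\end{equation}

(F2) The de Rham components of Hodge classes of weight zero on $A$ are fixed by~$\varphi$, by~\cite[Th.~4.14]{Og} and~\cite{Bl}.

\smallskip
By (F2), at $t=0$ the linear map $\pi=\varphi^f$ belongs to the de Rham form of~$M$, and $\varphi\eps=\eps^\sigma\varphi$. By horizontality, $\varphi\tau=\tau^\sigma\varphi$ holds over~$R$.

The map $\pi$ is induced by the Frobenius endomorphism of $A_\kappa$, so it is semisimple. The \emph{slope} of an eigenvalue $\alpha$ is the number $s$ with $|\alpha|=q^{-s}$. For a non-zero vector~$u$, we denote by $s(u)$ the largest slope of an eigenspace in which $u$ has a non-zero component.

\begin{lemma}\label{mean}
The mean of the slopes of $\pi$ on $\eps\T_x$ is $\frac1f\sum_{j=0}^{f-1}h(\eps^{\sigma^j})$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the fibre of $\widetilde\T\otimes R$ at $t=0$. By~\eqref{FL} we have $\Lambda=\sum_ip^{-i}\varphi(F^i\Lambda)$. Applying $\eps^\sigma$ gives $\eps^\sigma\Lambda=\sum_ip^{-i}\varphi(F^i\eps\Lambda)$. So the determinant of $\varphi:\eps\Lambda\to\eps^\sigma\Lambda$ has valuation $h(\eps)\cdot\operatorname{rank}\eps\Lambda$. We sum along the orbit of~$\eps$.
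\end{proof}

\subsection{The lowest Hodge component of a solution}
In the rest of this section, solutions have coefficients in~$K_\p$. A section $Y$ of $\tau\T$ decomposes as $Y=\sum_{i\geq a}Y_i$, where $a=a(\tau)$.

\begin{lemma}\label{wronskian}
There is $e\geq0$ such that, after discarding finitely many more primes, every solution $Y$ of $\tau\T$ satisfies
\[
|Y_a|_r\geq r^e\,|Y|_r\qquad\text{for }0<r<1.
\]
\end{lemma}

\begin{proof}
The Hodge filtration of $\T_x$ is given by $\mu\in\g_\C$, and $\tau\T$ is isotypic. So $\mu$ has the eigenvalue $a$ on the fibre of every non-zero subconnection of $\tau\T$. It follows that $F^{a+1}\tau\T$ contains no non-zero subconnection.

Dually, the annihilator of $F^{a+1}\tau\T$ generates $(\tau\T)^\vee$ as a connection at the generic point. We may thus choose sections $\ell_i$ of this annihilator, regular at~$x$, and integers $m_i\geq0$, such that the $\nabla_{d/dt}^{m_i}\ell_i$ form a basis at the generic point. Their determinant in a frame at $x$ is $t^{e_0}u$ with $u(0)\neq0$. For large~$p$, the $\ell_i$ are defined over $R$ and $u\in R^\times$.

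Since $Y$ is horizontal, we have $(\nabla_{d/dt}^{m_i}\ell_i)(Y)=(d/dt)^{m_i}(\ell_i(Y))$. This has norm at most $r^{-m_i}|\ell_i(Y)|_r\leq r^{-m_i}|Y_a|_r$. By Cramer's rule, $r^{e_0}|Y|_r\leq r^{-\max m_i}|Y_a|_r$.
\end{proof}

\subsection{Lower bound for the growth}
\begin{proposition}\label{growth}
Let $Y$ be a non-zero solution of $\tau\T$ with coefficients in a finite extension of~$K_\p$. Put $\bar a=\frac1f\sum_{j=0}^{f-1}a(\tau^{\sigma^j})$. Then
\[
\lambda_\p(Y)\geq s(Y(0))-\bar a.
\]
\end{proposition}

\begin{proof}
Expanding $Y$ in a basis of the extension, we reduce to coefficients in~$K_\p$. We take the same $e$ in Lemma~\ref{wronskian} for all the~$\tau$. By~\eqref{FL}, we have $|\varphi Y|_{r^{1/p}}=\max_ip^{-i}|Y_i|_r$. The lemma then gives
\[
p^{-a(\tau)}\,r^e\,|Y|_r\leq|\varphi Y|_{r^{1/p}}\leq p^{-a(\tau)}\,|Y|_r,
\]
and $\varphi Y$ is a solution of $\tau^\sigma\T$. We iterate $nf$ times. Since $\sum_jp^{-j}\leq2$, we obtain
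\begin{equation}\label{iterate}
q^{-n\bar a}\,r^{2e}\,|Y|_r\leq|\varphi^{nf}Y|_{r^{1/q^n}}\leq q^{-n\bar a}\,|Y|_r.
\end{equation}

We may assume that $\lambda_\p(Y)$ is finite. Fix $\lambda>\lambda_\p(Y)$, and let $\mathcal B$ be the space of solutions $Y'$ of $\tau\T$ for which
\[
\|Y'\|=\sup_{1/2\leq r<1}(-\log r)^\lambda\,|Y'|_r
\]
is finite. This is a normed $K_\p$-vector space of finite dimension, and it contains~$Y$. It is stable under $\varphi^f$, by the right-hand side of~\eqref{iterate}. The left-hand side, for $r=1/2$, gives
\[
\|\varphi^{nf}Y'\|\geq c(Y')\,q^{-n(\lambda+\bar a)}
\]
for all~$n$, with $c(Y')>0$ when $Y'\neq0$. So all the slopes of $\varphi^f$ on $\mathcal B$ are at most $\lambda+\bar a$.

The map $Y'\mapsto Y'(0)$ is injective and carries $\varphi^f$ to~$\pi$. Hence $s(Y(0))\leq\lambda+\bar a$.
\end{proof}

\section{Semistability of the Frobenius filtration}\label{sec:semistable}

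\subsection{Statement}
In this section $A$ is an abelian variety over a number field~$K$, with all its endomorphisms defined over~$K$. We assume that $A$ has good reduction at~$\p$, and that $p$ is odd and unramified in~$K$. We write $H_1(A)$ for de Rham homology over~$\Qb$. It is a representation of the de Rham form of the Mumford--Tate group~$M$, with commutant $\End(A)\otimes\Qb$. The Frobenius endomorphism $\pi$ of $A_\kappa$ acts on $H_1(A)\otimes\Qb_p$.

\begin{theorem}\label{semistable}
Let $V$ be an irreducible $M$-submodule of $H_1(A)$ or of its dual. Let $V'\subseteq V\otimes\Qb_p$ be a sum of eigenspaces of~$\pi$. Then every $\Qb$-subspace $W\subseteq V$ satisfies
\[
\dim\bigl(V'\cap(W\otimes\Qb_p)\bigr)\leq\frac{\dim V'}{\dim V}\cdot\dim W.
\]
\end{theorem}

\begin{proof}
The inequality is equivalent to the same inequality for the annihilators of $V'$ and $W$ in $V^\vee$. We may thus assume $V\subseteq H_1(A)$. We reduce to Theorem~\ref{det}.

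Choose a number field $F\subset\Qb$ which contains the eigenvalues of~$\pi$, and such that $V$ is the image of an idempotent $\eta\in\End(A)\otimes F$. There is an idempotent $e\in F[\pi]$ with $V'=e(V\otimes\Qb_p)$.

Let $B$ be the image of a non-zero multiple of $\eta$ acting on $A\otimes O_F$. Let $C\subseteq B_\kappa$ be the image of a non-zero multiple of~$e$, and let $Z$ be the crystalline homology of $C$ over~$\Qb_p$. Summing over the embeddings $\iota:F\to\Qb$, we have
\[
H_1(B)=\bigoplus_\iota\iota(\eta)H_1(A),\qquad Z=\bigoplus_\iota\iota(e\eta)\bigl(H_1(A)\otimes\Qb_p\bigr).
\]
The summands for the given embedding are $V$ and~$V'$. Endomorphisms of $A_\kappa$ have rational traces, so in each sum all the summands have the same dimension. Hence $\dim C/\dim B=\dim V'/\dim V$. Moreover $Z$ and $V'$ have the same intersection with $W\otimes\Qb_p$.

It remains to check that $V\cap H_1(B')=0$ for every abelian subvariety $B'\neq B$. This intersection is an $M$-submodule of~$V$, so it is $0$ or~$V$. Suppose it is~$V$. Choose $b\in\End(B_{\Qb})$ whose kernel has neutral component~$B'$. Then $bj=0$ in $\End(B_{\Qb})\otimes\Qb$, where $j\in F\otimes\Qb$ is the idempotent attached to the given embedding. The Galois conjugates of $j$ sum to~$1$. So $b=0$ and $B'=B$.
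\end{proof}

\subsection{Tensor constructions}
Let $V$ be a $\Qb$-vector space with a decreasing filtration of $V\otimes\Qb_p$, indexed by real numbers. The \emph{mean weight} of a non-zero $\Qb$-subspace is the mean of the jumps of the induced filtration, counted with multiplicity. One calls $V$ \emph{semistable} if no subspace has larger mean weight than~$V$.

By a theorem of Faltings and W\"ustholz, a tensor product of semistable spaces is semistable (\cite[Th.~4.1]{FW}; see also~\cite{To} and~\cite[Th.~1.2.1]{DOR}).

\begin{corollary}\label{tensor}
In the setting of~\S\ref{standing}, let $X$ be an isotypic $M$-submodule, defined over~$\Qb$, of a tensor construction on $H_1(A)$. Then, for every non-zero $u\in X$, the top slope $s(u)$ is at least the mean slope of $\pi$ on~$X$.
\end{corollary}

\begin{proof}
On every $M$-module, we define the filtration whose step of index $y$ is the sum of the eigenspaces of slope at most~$-y$. Since $\pi\in M(\Qb_p)$, these filtrations are compatible with tensor products and with all morphisms of $M$-modules.

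By Theorem~\ref{semistable} and summation by parts, the irreducible constituents of $H_1(A)$ and of its dual are semistable. So are their tensor products, and the direct factors of these. Hence every irreducible constituent of $X$ is semistable. These constituents are isomorphic to each other, so $X$ is semistable. The line spanned by $u$ has mean weight $-s(u)$, and the result follows.
\end{proof}

\section{A determinant on the universal vector extension}\label{sec:det}

\subsection{Standing hypotheses and main statement}
Let $B$ be an abelian variety of dimension~$g$ over a number field~$K$. We assume that $B$ has good reduction at~$\p$, and that $p$ is odd and unramified in~$K$. Let $C\subseteq B_\kappa$ be an abelian subvariety of dimension~$c$.

Let $E$ be the universal vector extension of~$B$. It has dimension $2g$, and $\Lie E_{\Qb}=H_1(B)$. Let $Z\subseteq H_1(B)\otimes\Qb_p$ be the crystalline homology of~$C$, which has dimension~$2c$.

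\begin{theorem}\label{det}
Let $W\subseteq H_1(B)$ be a $\Qb$-subspace such that $W\cap H_1(B')=0$ for every abelian subvariety $B'\neq B_{\Qb}$. Then
\[
\dim\bigl(Z\cap(W\otimes\Qb_p)\bigr)\leq\frac cg\cdot\dim W.
\]
\end{theorem}

The rest of the section proves this theorem. Put $w=\dim W$ and $z=\dim(Z+W\otimes\Qb_p)$, and assume that the inequality fails. Then $c>0$ and $0<w<2g$. The intersection has dimension $2c+w-z$, so our assumption reads
\begin{equation}\label{beta}
\beta:=\frac{w+c-wc/g}{z-c}>1.
\end{equation}

Let $K'/K$ be a finite extension over which $W$ is defined, and let $\p'$ be the place of $K'$ induced by~$\p$. Let $D_1,\dots,D_w$ be a basis of $W$ over~$K'$, viewed as invariant vector fields on~$E$. All implied constants depend only on these data and on the choices made below, and not on $m$ or~$n$.

\subsection{Embedding and heights}
We use Serre's compactification $\overline E$ of $E$~\cite{Se}. It is a projective bundle over $B$ on which $E$ acts, so the $D_l$ extend to it. Its boundary $\partial$ is a relative hyperplane. Multiplication by $2$ extends to $\overline E$, and $[2]^*\partial=\partial$. This construction can be made over the local ring of $K$ at~$\p$.

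Choose a line bundle $L$ on the model of~$B$, so ample that $\mathcal O(1)=\mathcal O(\partial)\otimes L$ is very ample on the model of~$\overline E$. Let $X_0,X_1,\dots$ be a basis of its integral sections. On $E$, the bundle $\mathcal O(1)$ is the pullback of~$L$.

Let $n$ be a power of~$2$. The height relative to $L$ is bounded on torsion points. The height relative to $\partial$ changes by $O(1)$ under multiplication by~$2$. Hence the Weil height in our embedding satisfies
\begin{equation}\label{height}
\operatorname{ht}(\xi)\ll1+\log n\qquad\text{for }\xi\in E[n].
\end{equation}

\subsection{A non-zero determinant}
Let $A_0\geq1$ be a large constant, and put
\[
m=\bigl\lfloor(n^{2g}/A_0)^{1/(2g-w)}\bigr\rfloor .
\]
We let $n$ tend to infinity. Thus $A_0m^{2g-w}\leq n^{2g}\ll m^{2g-w}$.

\begin{lemma}\label{zero}
If $A_0$ is large enough, a form of degree $m$ which vanishes to order greater than $2gm$ along~$W$, at every point of $E[n]$, vanishes on~$E$.
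\end{lemma}

\begin{proof}
Suppose not. We apply Philippon's zero estimate~\cite[Th.~2.1]{Ph} to the finite group $E[n]$. It gives a connected algebraic subgroup $E'\neq E$, of dimension $d'$ say, such that
\[
m^{w-w'}\cdot\#\bigl((E[n]+E')/E'\bigr)\cdot m^{d'}\leq A_1\,m^{2g}.
\]
Here $w'=\dim(W\cap\Lie E')$, and $A_1$ depends only on the embedding.

Let $B'$ be the image of $E'$ in~$B$, and let $g'=\dim B'$. The group $E'$ is a vector extension of~$B'$. By the universal property, $\Lie E'$ contains $H_1(B')$. In particular $B'\neq B$. By hypothesis $W\cap H_1(B')=0$, and so $w'\leq d'-2g'$.

The cardinality above is $n^{2(g-g')}\geq A_0^{1/g}\,m^{(2g-w)(g-g')/g}$. The left-hand side is therefore at least $A_0^{1/g}\,m^{2g+wg'/g}$. This is impossible if $A_0>A_1^g$.
\end{proof}

Choose monomials $P_1,\dots,P_\rho$ which form a basis of the forms of degree $m$ on~$\overline E$. We have $\rho\asymp m^{2g}$.

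Put $K_n=K'(E[n])$. For each $\xi\in E[n]$, choose homogeneous coordinates $x_j(\xi)\in K_n$, and an index $i=i(\xi)$ with $x_i(\xi)\neq0$. Consider the matrix with entries
\[
x_i(\xi)^m\cdot D^\alpha(P_j/X_i^m)(\xi).
\]
Its rows are indexed by~$j$. Its columns are indexed by the pairs $(\xi,\alpha)$ with $|\alpha|\leq2gm$, and we order them so that $|\alpha|$ is non-decreasing. By Lemma~\ref{zero}, this matrix has rank~$\rho$. We select the $\rho$ columns which are not linear combinations of earlier ones, and we call their determinant $\Delta\in K_n^\times$.

By the Leibniz rule, a change of $i(\xi)$ adds to each column a combination of earlier columns. So neither the selection nor $\Delta$ depends on the indices~$i(\xi)$. When working at a place $v$ of~$K_n$, we choose them so that
\[
|x_i(\xi)|_v=\|x(\xi)\|_v:=\max_j|x_j(\xi)|_v.
\]
We write $\Pi_v$ for the product of the $\|x(\xi)\|_v^m$ over the selected columns.

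\subsection{For every place}
On the affine chart $X_i\neq0$ of $\overline E$, each $D_l(X_j/X_i)$ is a fixed polynomial in the affine coordinates, with coefficients in~$K'$. By induction, $D^\alpha(P_j/X_i^m)$ is a polynomial of degree $O(m)$ in these coordinates. At a finite place, its coefficients are at most $H_v^{|\alpha|}$. At an infinite place, the sum of their absolute values is at most $(H_vm)^{|\alpha|}$. Here $H_v\geq1$ depends only on the place of $K'$ below~$v$, and it equals $1$ for all but finitely many of those.

The affine coordinates of $\xi$ have absolute value at most~$1$. We conclude that
\begin{equation}\label{liouville}
|\Delta|_v\leq\Pi_v\cdot
\begin{cases}
H_v^{2gm\rho}&\text{if $v$ is finite},\\
\rho!\,(H_vm)^{2gm\rho}&\text{if $v$ is infinite}.
\end{cases}
\end{equation}

\subsection{For the places above $\p'$}
\begin{proposition}\label{small}
Fix $\beta'$ with $1<\beta'<\beta$, and put $U=\lfloor m^{\beta'}\rfloor$. If $n$ is large enough, then every place $v$ of $K_n$ above $\p'$ satisfies
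\[
|\Delta|_v\leq\Pi_v\cdot p^{-\rho U/4}.
\]
\end{proposition}

\begin{proof}
Let $O_v$ be the ring of integers of the completion of $K_n$ at~$v$. We normalise lengths so that $O_v/p$ has length~$1$. The points of $E[n]$ are integral, since $n$ is prime to~$p$. We scale their coordinates so that $\|x(\xi)\|_v=1$.

\subsubsection*{A formal subgroup containing many torsion points}
We use the crystalline nature of the universal extension~\cite[Ch.~II]{MM}. Since $p$ is odd, $C$ determines a smooth commutative $p$-adic formal group scheme $\mathbf E(C)$ over the ring of Witt vectors of~$\kappa$. Its special fibre is the universal vector extension of~$C$, and its Lie algebra is the crystalline homology of~$C$. The inclusion $C\to B_\kappa$ induces a homomorphism $\psi$ from $\mathbf E(C)$ to the $p$-adic completion of~$E$. The image of $d\psi$ spans~$Z$.

The map $\psi$ is injective on the $n$-torsion. So $\psi(\mathbf E(C)[n])$ has index $n^{2g-2c}$ in $E[n]$.

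Choose integral vectors $\theta_1,\dots,\theta_{z-2c}\in\Lie E\otimes K'_{\p'}$ which span a complement of $Z$ in $Z+W$. Put
\[
\mathfrak Y=\mathbf E(C)_{O_v}\times\operatorname{Spf}O_v\langle y_1,\dots,y_{z-2c}\rangle .
\]
For each coset, we choose a representative $\xi_0\in E[n]$ and define a morphism
\[
\Psi_{\xi_0}:\mathfrak Y\to E,\qquad(b,y)\mapsto\xi_0+\psi(b)+\exp\Bigl(p\sum_jy_j\theta_j\Bigr).
\]
The exponential converges because $p$ is odd.

The differential of $\Psi_{\xi_0}$ spans $Z+W$. Hence there is an integer $A_2\geq0$, independent of $n$ and~$v$, such that each $p^{A_2}D_l$ is the image of an integral invariant vector field $\widetilde D_l$ on~$\mathfrak Y$.

\subsubsection*{Counting sections}
Multiplication by $p$ kills the vector part of $\mathbf E(C)_\kappa$. Its reduced image is therefore an abelian variety $C'$, isogenous to~$C$, which contains all the torsion of order prime to~$p$.

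Let $J$ be the ideal of the closed subscheme $C'_{O_v/p}\times\{0\}$ of $\mathfrak Y$. It is generated locally by a regular sequence, consisting of $p$ and $z-c$ other elements. The conormal bundle of a smooth subgroup is trivial. So $J/J^2$ is an extension of a trivial bundle of rank $z-c$ by a trivial line bundle. It follows that $J^j/J^{j+1}$ is an iterated extension of $\binom{j+z-c}{z-c}$ trivial line bundles.

The restriction of $\Psi_{\xi_0}^*\mathcal O(m)$ to $C'$ is the pullback of a translate of $L^m$ by the finite map $C'\to B_\kappa$. Its module of sections has length $O(m^c)$. Summing over $j<U$, we find that
\[
H^0\bigl(\mathfrak Y,\ \Psi_{\xi_0}^*\mathcal O(m)\otimes\mathcal O_{\mathfrak Y}/J^U\bigr)
\]
has length $O(m^cU^{z-c+1})$.

Let $\Lambda$ be the free $O_v$-module with basis $P_1,\dots,P_\rho$. Let $\Lambda'$ be the submodule of forms whose pullbacks by all the $\Psi_{\xi_0}$ vanish modulo~$J^U$. The length $\ell$ of $\Lambda/\Lambda'$ satisfies
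\[
\frac{\ell}{\rho U}\ll\frac{n^{2g-2c}\,m^c\,U^{z-c}}{m^{2g}}\ll m^{\beta'(z-c)-(w+c-wc/g)}=m^{-(\beta-\beta')(z-c)}.
\]
So $\ell\leq\rho U/2$ for large~$n$.

\subsubsection*{Divisibility of the determinant}
Multiply each selected column $(\xi,\alpha)$ by $p^{A_2|\alpha|}$. Write $\xi=\Psi_{\xi_0}(b,0)$ with $b\in\mathbf E(C)[n]$. Up to a unit, this column is now the linear form
\[
P\mapsto\widetilde D^\alpha\bigl(\Psi_{\xi_0}^*(P/X_i^m)\bigr)(b,0)
\]
on~$\Lambda$. It takes values in~$O_v$.

Each $\widetilde D_l$ maps $J^j$ into $J^{j-1}$, and evaluation at $(b,0)$ maps $J$ into $pO_v$. So this linear form maps $\Lambda'$ into $p^{U'}O_v$, where $U'=U-2gm$.

The image of the resulting map $\Lambda\to(O_v/p^{U'})^\rho$ thus has length at most~$\ell$. Its cokernel has length at least $\rho U'-\ell$. The determinant of the scaled matrix therefore has valuation at least $\rho U'-\ell$. Undoing the scaling, we see that $\Delta$ has valuation at least
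\[
\rho\,\bigl(U/2-2gm-2gmA_2\bigr).
\]
As $\beta'>1$, this is at least $\rho U/4$ for large~$n$.
\end{proof}

\subsection{Conclusion}
We apply the product formula to $\Delta\neq0$, giving each place $v$ the weight $[K_{n,v}:\Q_v]/[K_n:\Q]$. The places above $\p'$ have total weight at least $1/[K':\Q]$. At those places we use Proposition~\ref{small}, and at the others we use~\eqref{liouville}.

The factors $\Pi_v$ contribute at most $\rho m\max_\xi\operatorname{ht}(\xi)$. This is $O(\rho m\log m)$ by~\eqref{height}. The other factors in~\eqref{liouville} contribute $O(\rho m\log m)$ as well. After dividing by~$\rho$, we obtain
\[
\frac{\lfloor m^{\beta'}\rfloor\log p}{4\,[K':\Q]}\ll m\log m .
\]
Since $\beta'>1$, this fails for large~$n$. So~\eqref{beta} cannot hold, and Theorem~\ref{det} is proved.\qed

\end{document}
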